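\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\eps}{\epsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newenvironment{proof}{\noindent{\bf Proof:} \hspace*{1em}}{
\hspace*{\fill} $\square$\medskip }

\begin{document}
\title{Flux fluctuations in the cubic dimer model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study uniformly random dimer coverings of $\Z^d$ for $d\ge3$. Here there is no height function, and a covering is described by a divergence-free flow. Huse, Krauth, Moessner and Sondhi predicted that on $\Z^3$ this flow is in a ``Coulomb phase'', with the fluctuations of a Gaussian divergence-free field. We prove the predicted covariance up to multiplicative constants, in every dimension $d\ge3$. The flux around a torus of side $L$ has variance of order $L^{d-2}$, and the flux through a flat window of side $R$ has variance of order $R^{d-2}\log R$. The rescaled flow has non-degenerate sub-Gaussian limit points. We also show that the model is critical: dimer correlations are not summable, and along an axis they decay no faster than $r^{-d}$.
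\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Dimers and flows}

A {\bf dimer covering} of a graph is a set of edges which contains each vertex exactly once. On a bipartite graph a covering defines a flow: send one unit from the even end of each dimer to its odd end. After subtracting a fixed reference flow the result is divergence-free.

In the plane, the flux of this flow across a path is the increment of the {\bf height function}. Kenyon showed that the height fluctuations converge to the Gaussian free field, on the square lattice \cite{K.GFF} and around curved limit shapes on the honeycomb lattice \cite{K.honey}. The proofs rest on the inverse Kasteleyn matrix.

In higher dimensions both the height function and the Kasteleyn matrix are lost. The flow remains, and one can ask how it fluctuates. That is the subject of this paper.

Let $d\ge3$, let $L$ be a large multiple of $4$, and take the uniform measure on dimer coverings of $\T=(\Z/L\Z)^d$. Let $n_j(x)$ be the indicator of a dimer on the edge from $x$ to $x+e_j$. Its mean is $1/2d$. The {\bf dimer flow} is
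$$J_j(x)=(-1)^{x}\Big(n_j(x)-\frac1{2d}\Big),\qquad (-1)^x=(-1)^{x_1+\dots+x_d}.$$
Since each vertex is covered once,
\begin{equation}\label{div}
\sum_{j=1}^d\big(J_j(x)-J_j(x-e_j)\big)=0.
\end{equation}
We write $\mu$ for any subsequential local limit of these measures as $L\to\infty$. It is a translation-invariant Gibbs measure on dimer coverings of $\Z^d$. The letters $c,C$ denote positive constants which depend only on $d$ and may change from line to line.

\subsection{Results}

\subsubsection{Flux}

The {\bf total flux} around the torus is $W=\sum_{x:\,x_1=t}J_1(x)$. By (\ref{div}) it does not depend on $t$.

\begin{thm}\label{flux}
For all large $L$ and all real $s$,
$$cL^{d-2}\le\Var W\le CL^{d-2},\qquad \E\exp\big(sL^{1-d/2}W\big)\le e^{Cs^2}.$$
\end{thm}

The analogue of a height difference is the flux through a window,
$$W_R=\sum_{y\in\{1,\dots,R\}^{d-1}}J_1(0,y).$$
By (\ref{div}), the same flux passes through any surface with the same boundary.

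\begin{thm}\label{window}
Under $\mu$, for all $R\ge2$,
$$cR^{d-2}\log R\le\Var W_R\le CR^{d-2}\log R.$$
\end{thm}

Setting $d=2$ in this formula gives the logarithmic variance of planar height functions.

\subsubsection{Fluctuations}

For $k$ in $\T^*=\frac{2\pi}L\Z^d\cap(-\pi,\pi]^d$ define
$$\hat J_j(k)=L^{-d/2}\sum_xe^{-ik\cdot(x+e_j/2)}J_j(x),\qquad S_{ij}(k)=\E\,\hat J_i(k)\overline{\hat J_j(k)}.$$
The matrix $S(k)$ is the {\bf structure factor}. Let $q=q(k)$ be the vector with coordinates $q_j=2\sin(k_j/2)$. Equation (\ref{div}) says that $q\cdot\hat J(k)=0$. For $k\ne0$ let $P(k)$ be the orthogonal projection onto $q^\perp$. Our main result is that this constraint determines the covariance up to constants.

\begin{thm}\label{main}
For all large $L$ and all $k\in\T^*$ with $C/L\le|k|\le c$,
$$cP(k)\le S(k)\le CP(k)$$
as quadratic forms.
\end{thm}

For a smooth compactly supported vector field $f$ on $\R^d$, put
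$$J_\eps(f)=\eps^{d/2}\sum_{x,j}f_j\big(\eps(x+e_j/2)\big)J_j(x).$$
Let $\mathcal Pf$ be the $L^2$-projection of $f$ onto divergence-free vector fields.

\begin{thm}\label{scaling}
Under $\mu$,
$$c\|\mathcal Pf\|_{L^2}^2\le\liminf_{\eps\to0}\Var J_\eps(f)\le\limsup_{\eps\to0}\Var J_\eps(f)\le C\|\mathcal Pf\|_{L^2}^2,$$
and $\limsup_{\eps\to0}\E\,e^{J_\eps(f)}\le\exp(C\|f\|_{L^2}^2)$.
\end{thm}

Thus $J_\eps(f)$ is tight, its limit points are sub-Gaussian, and they vanish only when $f$ is a gradient.

\subsubsection{Correlations}

\begin{thm}\label{corr}
Under $\mu$, for every even $r\ge2$,
$$\Cov\big(n_1(0),n_1(re_1)\big)\ge cr^{-d}.$$
Moreover $\sum_x|\Cov(n_1(0),n_1(x))|=\infty$.
\end{thm}

Let $Z$ be the number of coverings of $\T$. For $x\ne0$ let $ZG(x)$ be the number of coverings of $\T\setminus\{0,x\}$, and set $G(0)=0$. We call $G$ the {\bf monomer correlation}, and write $\hat G(k)=\sum_xe^{-ik\cdot x}G(x)$. At long wavelengths it behaves like a constant plus a Coulomb potential.

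\begin{thm}\label{monomer}
For all large $L$ we have $\hat G(0)\ge cL^d$, and for $C/L\le|k|\le c$,
$$c|k|^{-2}\le\hat G(k)\le C|k|^{-2}.$$
\end{thm}

These behaviors were predicted for $\Z^3$, and tested numerically, by Huse, Krauth, Moessner and Sondhi \cite{HKMS}; see also \cite{Henley}. The closest rigorous work concerns monomers. The first assertion and the upper bound of Theorem \ref{monomer} are due to Salmhofer and Seiler \cite{SS} for $d\ge4$ and to Taggi \cite{Taggi} for $d\ge3$. We include a short proof of them, with a sharper infrared bound. Quitmann and Taggi \cite{QT} deduced that the double-dimer model has macroscopic loops. Chandgotia, Sheffield and Wolfram \cite{CSW} proved a large deviation principle and limit shapes in three dimensions. To our knowledge the order of the fluctuations of the flow was not known for any $d\ge3$, and exponential decay of the dimer correlations had not been ruled out. The recent fluctuation theorems for polygons \cite{Huang} and for tilted Ising interfaces \cite{LL} concern two-dimensional surfaces and start from planar dimers.

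We do not prove that the limit points of $J_\eps$ are Gaussian, or that $S(k)$ is asymptotic to a multiple of $P(k)$. We also do not prove that $\mu$ is unique, or a pointwise upper bound matching Theorem \ref{corr}. Our methods apply only at mean flux zero.

\subsection{The Gaussian divergence-free field}

The {\bf Gaussian divergence-free field} is the projection of vector white noise onto divergence-free fields. Its pairing with $f$ is a centered Gaussian variable of variance $\|\mathcal Pf\|_{L^2}^2$. Away from the origin its covariance is the dipole kernel, a multiple of
$$\frac{d\,x_ix_j-\delta_{ij}|x|^2}{|x|^{d+2}}.$$
For $d=2$ it is the gradient of the Gaussian free field, rotated by a right angle. Theorem \ref{scaling} compares the dimer flow with this field from both sides.

\subsection{Proof outline}

Our tool is the transfer matrix, introduced for planar dimers by Lieb \cite{Lieb}. We never diagonalize it explicitly. We use its symmetry, which expresses the reflection positivity of the model \cite{HL}.
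\begin{enumerate}
\item Giving opposite weights to the two parallel sides of a plaquette amounts to inserting, between two transfer matrices, a matrix which is orthogonal to first order. This gives the upper bounds on the flow (section \ref{upperflow}).
\item Exact rotations on single edges give an infrared bound for monomers, and then long-range order (section \ref{uppermon}). This follows the method of \cite{FSS,KLS}.
\item Flux and monomers do not commute as operators. Given long-range order, an upper bound on one becomes a lower bound on the other (sections \ref{zero} and \ref{uncert}). Such uncertainty inequalities were used for quantum systems by Pitaevskii and Stringari \cite{PS} and by Momoi \cite{Momoi}. Treating the order parameter as a bounded operator follows Koma and Tasaki \cite{KT}.
\item The spectral theorem locates the energies at which these fluctuations occur. Monotonicity in $k$ then extends the lower bound to every polarization (section \ref{general}).
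\end{enumerate}

\section{Definitions}

\subsection{Symmetries}

A translation by $e_j$ changes the sign of $J$, so the covariance of $J$ is translation-invariant. Invariance under $x\mapsto-x$ shows that $S(k)$ is real and symmetric. Invariance under $x_j\mapsto-x_j$ shows that
\begin{equation}\label{block}
S_{ij}(k)=0\quad\text{if $k_j=0$ and $i\ne j$.}
\end{equation}
We also have $S(k)q=0$. The function $G$ is even in each coordinate, equals $1/2d$ at the neighbors of $0$, and vanishes at even vertices. So $\hat G$ is real and
\begin{equation}\label{anti}
\hat G\big(k+(\pi,\dots,\pi)\big)=-\hat G(k).
\end{equation}
Any statement about the first coordinate direction holds for the others by symmetry.

\subsection{Transfer matrices}

Write $x=(t,y)$ and $k=(k_1,p)$, where $y\in\Sigma=(\Z/L\Z)^{d-1}$. Let $V=|\Sigma|=L^{d-1}$. {\bf Layer} $t$ is the set $\{t\}\times\Sigma$, and {\bf wall} $t$ is the set of edges between layers $t$ and $t+1$. The dimers in wall $t$ form a set $A_t\subset\Sigma$.

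The {\bf transfer matrix} $T$ is indexed by subsets of $\Sigma$. If $A$ and $B$ are disjoint, $T(A,B)$ is the number of coverings of $\Sigma\setminus(A\cup B)$. Otherwise it is zero. Thus $T$ is real and symmetric, and $Z=\Tr T^L$. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. Since $L$ is even, H\"older's inequality for Schatten norms gives
\begin{equation}\label{holder}
|\Tr(TU_1TU_2\cdots TU_L)|\le Z\prod_t\|U_t\|
\end{equation}
for any matrices $U_t$.

Let $a_y(A,B)=1$ if $y\notin A$ and $B=A\cup\{y\}$, and $a_y(A,B)=0$ otherwise. Then $a_yT$ is the transfer matrix of a layer with the vertex $y$ removed. It is symmetric, so
\begin{equation}\label{aT}
a_yT=Ta_y^*.
\end{equation}
The matrix $a_y^*a_y$ is diagonal, with entries $1_{y\in A}$. Matrices attached to different sites commute.

\subsection{Spectral measures}

\begin{lemma}\label{spec}
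Let $B$ be a complex symmetric matrix, let $l\ge2$ be even, and fix a sign $\pm$. There is a positive measure $\nu$ on $[-1,1]$ such that
$$\Tr\big(B^*(\pm T)^sBT^{l-s}\big)=\int(\xi^s+\xi^{l-s})\,d\nu(\xi),\qquad 0\le s\le l.$$
\end{lemma}

\begin{proof}
In a real orthonormal eigenbasis of $T$, the trace equals
$\sum_{\alpha,\beta}|B_{\alpha\beta}|^2(\pm\lambda_\alpha)^s\lambda_\beta^{l-s}$, and $B_{\alpha\beta}=B_{\beta\alpha}$. Terms with $\lambda_\alpha=\lambda_\beta=0$ vanish. Otherwise suppose $|\lambda_\alpha|\le|\lambda_\beta|$ and put $\xi=\pm\lambda_\alpha/\lambda_\beta$. The terms $(\alpha,\beta)$ and $(\beta,\alpha)$ add up to $|B_{\alpha\beta}|^2\lambda_\beta^l(\xi^s+\xi^{l-s})$. A diagonal term is half of this.
\end{proof}

\begin{lemma}\label{mono}
Fix all coordinates of $k$ except $k_j$. Then $\hat G(k)$ is a nonincreasing function of $|k_j|$. If $w\in\R^d$ has $w_j=0$, then $w\cdot S(k)w$ is a nondecreasing function of $|k_j|$.
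\end{lemma}

\begin{proof}
Take $j=1$. For $|\xi|<1$ and $e^{iLk_1}=1$,
\begin{equation}\label{kernel}
\sum_{t=1}^{L-1}e^{-ik_1t}(\xi^{t-1}+\xi^{L-1-t})
=2\,\frac{(1+\xi^L)\cos k_1-\xi-\xi^{L-1}}{1-2\xi\cos k_1+\xi^2}.
\end{equation}
The derivative of the right side in $\cos k_1$ has the sign of $(1-\xi^2)(1-\xi^L)$. So the left side is nonincreasing in $|k_1|$. By continuity this also holds for $\xi=\pm1$.

Define
$$\Gamma_p(t)=\sum_ye^{-ip\cdot y}G(t,y),\qquad B=V^{-1/2}\sum_ye^{-ip\cdot y}a_yT.$$
For $1\le t\le L-1$ we have $\Gamma_p(t)=Z^{-1}\Tr(B^*T^{t-1}BT^{L-1-t})$. By Lemma \ref{spec} with $l=L-2$, the function $\hat G(k_1,p)$ is $\Gamma_p(0)$ plus a positive mixture of the functions (\ref{kernel}).

For the second claim, write $w\cdot\hat J(k)=L^{-1/2}\sum_te^{-ik_1t}X_t$. Here $X_t$ is $(-1)^t$ times a fixed function of the dimers within layer $t$. Let $B(A,A')$ be the sum of this function over the coverings counted by $T(A,A')$. Then $B$ is symmetric, and for $1\le t\le L-1$,
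$$\E X_t\overline{X_0}=-Z^{-1}\Tr\big(B^*(-T)^{t-1}BT^{L-1-t}\big).$$
So $w\cdot S(k)w$ is $\E|X_0|^2$ minus a positive mixture of the functions (\ref{kernel}).
\end{proof}

For the component of $J$ normal to the layers, define
$$Y_t(p)=V^{-1/2}\sum_ye^{-ip\cdot y}J_1(t,y),\qquad g_p(t)=\E\,Y_t(p)\overline{Y_0(p)}.$$
Thus $g_p(t)=L^{-1}\sum_{k_1}e^{ik_1t}S_{11}(k_1,p)$. The variable $(-1)^tY_t(p)$ is the entry at $A_t$ of the diagonal matrix
$$N_p=V^{-1/2}\sum_ye^{-ip\cdot y}(-1)^y\Big(a_y^*a_y-\frac1{2d}\Big).$$
Hence $g_p(t)=Z^{-1}\Tr(N_p^*(-T)^tN_pT^{L-t})$. Lemma \ref{spec} gives a positive measure $\nu_p$ with
\begin{equation}\label{nup}
g_p(t)=\int(\xi^t+\xi^{L-t})\,d\nu_p,\qquad
S_{11}(k_1,p)=\int\frac{(1-\xi^L)(1-\xi^2)}{|1-\xi e^{ik_1}|^2}\,d\nu_p.
\end{equation}
The last integrand is the polynomial $\sum_{t=0}^{L-1}e^{-ik_1t}(\xi^t+\xi^{L-t})$, and it is nonnegative on $[-1,1]$.

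\section{Upper bounds}

\subsection{The flow}\label{upperflow}

\begin{lemma}\label{dom}
For any real numbers $\theta_{ij}(x)$, $i\ne j$,
$$\E\exp\Big(\sum_{x}\sum_{i\ne j}\theta_{ij}(x)\big(J_j(x)+J_j(x+e_i)\big)\Big)\le\exp\Big(C\sum_{x}\sum_{i\ne j}\theta_{ij}(x)^2\Big).$$
\end{lemma}

\begin{proof}
By H\"older's inequality it suffices to treat a single pair $(i,j)$, with the parities of $x_i$ and $x_j$ fixed. Take $i=1$. We have
$$J_j(x)+J_j(x+e_1)=(-1)^x\big(n_j(x)-n_j(x+e_1)\big).$$
So we are given a family of vertex-disjoint plaquettes, each crossing a wall. Each has an edge $\{y,y'\}$ in layer $t$ with a weight $e^{\theta}$, and the corresponding edge in layer $t+1$ with weight $e^{-\theta}$.

Realize these weights by keeping the two original edges and adding parallel copies of them, with weights $\alpha=e^\theta-1$ and $\alpha'=e^{-\theta}-1$. Record which of $y,y'$ are covered in layer $t$ by an edge of wall $t$ or by the added edge. Record the same for layer $t+1$. Let $u$ be the $4\times4$ matrix which gives the total weight of each pair of records. It is the identity on the states $\{y\}$ and $\{y'\}$. On the states $\emptyset$ and $\{y,y'\}$ it is
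$$\begin{pmatrix}1&\alpha'\\ \alpha&1+\alpha\alpha'\end{pmatrix}.$$
Indeed, the lower right entry counts either the two wall edges or the two added edges.

For $|\theta|\le1$ this block is
$\left(\begin{smallmatrix}1&-\theta\\ \theta&1\end{smallmatrix}\right)+O(\theta^2)$, so its norm is $1+O(\theta^2)$. For $|\theta|\ge1$ its entries are $O(e^{|\theta|})$. In both cases $\|u\|\le e^{C\theta^2}$.

Let $U_t$ be the tensor product of the matrices $u$ in wall $t$, with the identity at the remaining sites. The expectation in the lemma is $Z^{-1}\Tr\prod_t(TU_t)$. Now apply (\ref{holder}).
\end{proof}

Expanding to second order and taking plane waves for $\theta$ gives $|1+e^{ik_i}|^2S_{jj}(k)\le C$ for $i\ne j$. Therefore
\begin{equation}\label{Sup}
S_{jj}(k)\le C\quad\text{if $|k_i|\le\pi/2$ for some $i\ne j$.}
\end{equation}
Since $S(k)q=0$, this proves the upper bound in Theorem \ref{main}. Taking $\theta_{21}$ constant and the other $\theta_{ij}$ zero gives the exponential bound in Theorem \ref{flux}, and so the upper bound on $\Var W$.

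Let $0<|p|\le1$. Since $d\ge3$, for each $j$ there is an $i\notin\{1,j\}$, so (\ref{Sup}) bounds $S_{jj}(k_1,p)$ for all $j$ and all $k_1$. From $q_1\hat J_1=-\sum_{j\ge2}q_j\hat J_j$ we get
$$S_{11}(k_1,p)\le C\min(1,|p|^2/k_1^2).$$
Summing over $k_1$, and using $|p|\ge2\pi/L$, we obtain
\begin{equation}\label{gup}
g_p(0)\le C|p|,\qquad g_p(0)-g_p(1)\le C|p|^2\qquad(0<|p|\le1).
\end{equation}

\subsection{Monomers}\label{uppermon}

Let $\lambda(k)=d^{-1}\sum_j\cos k_j$.

\begin{lemma}\label{IR}
For $k\ne0$,
$$\hat G(k)\le\Big(1-\frac1d\Big)\frac1{2d\,(1-\lambda(k))}.$$
\end{lemma}

The factor $1-1/d$ is what makes the next lemma work for $d=3$.
\medskip

\begin{proof}
Let $u_0(s)=(\cos s,\sin s)$ and $u_1(s)=(-\sin s,\cos s)$, and let $h:\T\to\R/2\pi\Z$. Consider configurations in which each vertex selects exactly one of its edges. Give the edge $xx'$ the weight $u_\eta(h_x)\cdot u_{\eta'}(h_{x'})$, where $\eta$ and $\eta'$ indicate whether $x$ and $x'$ select it. Let $Z(h)$ be the sum over configurations of the product of the edge weights. If $h$ is constant, only dimer coverings contribute and $Z(h)=Z$.

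We claim that $|Z(h)|\le Z$. Cut $\T$ into two halves along two opposite walls, in any coordinate direction. Then $Z(h)$ is the inner product of two vectors, one determined by each half, in the tensor product of one copy of $\R^2$ for each cut edge. Hence $Z(h)^2\le Z(h')Z(h'')$, where $h'$ and $h''$ are obtained by reflecting the two halves of $h$. Among the maximizers of $|Z(h)|$, take one with the fewest edges across which $h$ changes. If there is such an edge, cut through it. Both $h'$ and $h''$ are maximizers, and one of them has fewer such edges. So the chosen maximizer is constant, which proves the claim.

Now expand for small real $h$. Let $\Delta h(x)=\sum_{x'\sim x}(h_x-h_{x'})$. An edge selected by both of its ends, or by neither, has weight $\cos(h_x-h_{x'})$. An edge selected only by $x$ has weight $\sin(h_{x'}-h_x)$; we then call $x$ unmatched. The number of unmatched vertices is even. Configurations with none contribute
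$$Z\big(1-\tfrac12\la h,\Delta h\ra\big)+O(|h|^3).$$
Those whose unmatched vertices are $x$ and $x'$ contribute
$$Z\,G(x-x')\big(\Delta h(x)\Delta h(x')+1_{x\sim x'}(h_x-h_{x'})^2\big)+O(|h|^3).$$
The last term in parentheses removes the choice in which both vertices select the edge $xx'$. All other configurations are of higher order. Since $G=1/2d$ at neighbors, $Z(h)\le Z$ gives
$$\la\Delta h,G*\Delta h\ra\le(1-1/d)\la h,\Delta h\ra.$$
The eigenvalues of $\Delta$ are $2d(1-\lambda(k))$, and the lemma follows.
\end{proof}

Together with (\ref{anti}) this gives
\begin{equation}\label{Gup}
|\hat G(k_1,p)|\le\frac C{k_1^2+|p|^2}\qquad(|p|\le1,\ k\ne0).
\end{equation}

\begin{lemma}\label{LRO}
Let $m^2=2L^{-d}\hat G(0)$. Then $m^2\ge c$ for large $L$.
\end{lemma}

\begin{proof}
By Fourier inversion at the neighbors of $0$, and by (\ref{anti}),
$$\frac1{2d}=L^{-d}\sum_k\lambda(k)\hat G(k)=m^2+2L^{-d}\sum_{k\ne0,\ \lambda(k)>0}\lambda(k)\hat G(k).$$
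Lemma \ref{IR} then gives
$$\liminf_{L\to\infty}2d\,m^2\ge1-\Big(1-\frac1d\Big)I_d,\qquad I_d=\int\frac{|\lambda|}{1-|\lambda|}=\int\frac{\lambda^2+|\lambda|}{1-\lambda^2},$$
where the integrals are averages over $[-\pi,\pi]^d$. Let $r_d=\int\lambda^2/(1-\lambda^2)$, the expected number of returns of simple random walk to its starting point. By Cauchy--Schwarz, $I_d\le r_d+\sqrt{r_d(1+r_d)}$.

The classical values are $r_3=0.516\ldots$ \cite{Watson} and $r_4=0.239\ldots$ \cite{Montroll}. Moreover $1+r_d=\int(1-\lambda)^{-1}$ is nonincreasing in $d$. This follows from Jensen's inequality, since $\lambda$ is the mean of the $d$ averages obtained by omitting one coordinate. Hence $\frac23I_3<0.94$, and $I_d<0.79$ for $d\ge4$.
\end{proof}

\section{Zero-momentum case}\label{zero}

In this section we finish the proof of Theorem \ref{flux}. The operators introduced here are used again for general $k$.

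\subsection{Monomer operators}

Let $Q=T^{L/2}/\sqrt Z$. It is positive semidefinite because $4$ divides $L$, and $\|Q\|_2=1$. For a matrix $X$ write $\la X\ra=\Tr(Q^2X)$. We think of $X$ as inserted at wall $0$.

Put $b_y=a_y$ for even $y$, and $b_y=a_y^*$ for odd $y$. Then
\begin{equation}\label{comm}
\big[(-1)^ya_y^*a_y,\,b_y\big]=-b_y,\qquad\|b_y\|=\big\|[b_y,b_y^*]\big\|=1.
\end{equation}
Define
$$M=V^{-1}\sum_yb_y,\qquad B_p=V^{-1/2}\sum_ye^{ip\cdot y}b_y.$$
By (\ref{comm}),
\begin{equation}\label{norms}
\|M\|\le1,\quad\big\|[M,M^*]\big\|\le V^{-1},\quad\big\|[B_p,B_p^*]\big\|\le1,\quad\big\|[B_p^*,M]\big\|\le1.
\end{equation}

By (\ref{aT}), inserting $a_y$ at wall $t$ removes the vertex $(t+1,y)$, and inserting $a_y^*$ removes $(t,y)$. So at an even wall, $b_y^*$ removes the even end of the edge $y$, and $b_y$ removes its odd end. It follows that
$$\la b_y^*b_{y'}\ra=G(0,y'-y)+G(1,y'-y).$$
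The only exception is when $y=y'$ is odd. Then the factors are in the order $a_ya_y^*$, and one must add $1-1/d$. Therefore
\begin{equation}\label{BB}
\la B_p^*B_p\ra=\Gamma_p(0)+\Gamma_p(1)+O(1).
\end{equation}
In the same way, with $t=L/2$,
\begin{equation}\label{QMQM}
\Tr(QM^*QM)=\frac1{2V}\big(\Gamma_0(t-1)+2\Gamma_0(t)+\Gamma_0(t+1)\big).
\end{equation}

Now $\Gamma_p(t)=L^{-1}\sum_{k_1}e^{ik_1t}\hat G(k_1,p)$. By (\ref{Gup}), for every $t$,
$$V^{-1}\Gamma_0(t)=\tfrac12m^2+O(L^{2-d}),\qquad|\Gamma_p(t)|\le C/|p|\quad(0<|p|\le1).$$
Since $B_0=V^{1/2}M$, we conclude from (\ref{norms})--(\ref{QMQM}) that
\begin{equation}\label{three}
\la M^*M\ra,\quad\la MM^*\ra,\quad\Tr(QM^*QM)\quad\text{all equal }\ m^2+O(L^{2-d}),
\end{equation}
and that
\begin{equation}\label{Bup}
\la B_p^*B_p\ra\le C/|p|\qquad(0<|p|\le1).
\end{equation}

\subsection{Total flux}

Let $N=\sum_y(-1)^ya_y^*a_y$. Its entry at $A_0$ is $W$, so $\sigma=\|NQ\|_2$ is the standard deviation of $W$. If $T(A,B)\ne0$ then $A\cup B$ has as many even as odd sites. Hence $NT=-TN$, and $N$ commutes with $Q$.

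Let $D=QM-MQ$. By (\ref{three}),
$$\|D\|_2^2=\la MM^*\ra+\la M^*M\ra-2\Tr(QM^*QM)\le CL^{2-d}.$$

Write $(X,Y)=\Tr X^*Y$. By (\ref{comm}) we have $M=MN-NM$, so
$$\la M^*M\ra=\la NM^*M\ra-(MQ,NMQ).$$
By (\ref{norms}), the term $\la NM^*M\ra$ differs from $\la NMM^*\ra=(QM,NQM)$ by at most $\sigma/V$. Furthermore
$$(QM,NQM)-(MQ,NMQ)=(D,NQM)+(NMQ,D).$$
Here $\|NQM\|_2\le\sigma$ and $\|NMQ\|_2=\|M(N-1)Q\|_2\le\sigma+1$. With Lemma \ref{LRO} and (\ref{three}) this gives
$$c\le(2\sigma+1)\|D\|_2+\sigma/V\le C(\sigma+1)L^{1-d/2}.$$
Since $d\ge3$, it follows that $\sigma\ge cL^{d/2-1}$ for large $L$. This completes the proof of Theorem \ref{flux}.

\section{General momenta}\label{general}

\subsection{An uncertainty inequality}\label{uncert}

\begin{lemma}\label{unc}
For large $L$ and $0<|p|\le1$ we have $g_p(0)\ge c|p|$. If also $|p|\le c$, then $\Gamma_p(0)+\Gamma_p(1)\ge c/|p|$.
\end{lemma}

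\begin{proof}
By (\ref{comm}), $[N_p,B_p]=-M$ and $[N_p,M^*]=V^{-1}B_p^*$. So for $X=M^*B_p$,
$$[N_p,X]=-M^*M+V^{-1}B_p^*B_p.$$
By (\ref{Bup}), the last term has expectation $O(L^{2-d})$. Hence $|\la[N_p,X]\ra|\ge c$.

On the other hand $\la N_p^*N_p\ra=\la N_pN_p^*\ra=g_p(0)$, so Cauchy--Schwarz gives
$$|\la[N_p,X]\ra|\le g_p(0)^{1/2}\big(\|XQ\|_2+\|X^*Q\|_2\big).$$
By (\ref{norms}),
$$\|XQ\|_2\le\|B_pQ\|_2,\qquad\|X^*Q\|_2=\|B_p^*MQ\|_2\le\|B_p^*Q\|_2+1\le\|B_pQ\|_2+2.$$
We have shown that
$$g_p(0)\,\big(1+\la B_p^*B_p\ra\big)\ge c.$$
The first claim now follows from (\ref{Bup}). The second follows from (\ref{gup}) and (\ref{BB}).
\end{proof}

\subsection{Linear dispersion}

\begin{lemma}\label{disp}
There are constants $0<a<1<A$, $K\ge1/a$ and $0<c_0\le1/(2A)$ such that, for $K/L\le|p|\le c_0$,
$$\nu_p\big([1-A|p|,\,1-a|p|]\big)\ge c|p|.$$
\end{lemma}

\begin{proof}
By (\ref{nup}) and Lemma \ref{unc}, the total mass of $\nu_p$ is at least $g_p(0)/2\ge c_1|p|$. We bound the mass on either side of the interval.

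By (\ref{gup}),
$$\int(1-\xi)(1-\xi^{L-1})\,d\nu_p=g_p(0)-g_p(1)\le C|p|^2.$$
The integrand is nonnegative. For $\xi<1-A|p|$ it is at least $A|p|/2$, because $|p|\ge2\pi/L$ and $L-1$ is odd. So such $\xi$ have mass at most $2C|p|/A$.

By (\ref{Sup}), $S_{11}(0,p)\le C$. For $\xi\in[\frac12,1]$, the integrand in (\ref{nup}) at $k_1=0$ is at least $\sum_{t<L}\xi^t\ge c\min(L,(1-\xi)^{-1})$. So the mass of $\{\xi>1-a|p|\}$ is at most $C\max(a|p|,1/L)$.

Choose $A$ large, $a$ small and $K$ large, so that each of these two masses is at most $c_1|p|/3$.
\end{proof}

On the interval of Lemma \ref{disp} we have $1-\xi^L\ge\frac12$, $1-\xi^2\ge a|p|$ and $|1-\xi e^{ik_1}|^2\le A^2|p|^2+k_1^2$. So (\ref{nup}) gives
\begin{equation}\label{S11}
S_{11}(k_1,p)\ge c\,\frac{|p|^2}{|p|^2+k_1^2}\qquad(K/L\le|p|\le c_0).
\end{equation}

\subsection{The structure factor}

We now prove the lower bound in Theorem \ref{main}. Suppose that $|k|\le c_0$ and $\max_j|k_j|\ge K/L$. We use induction on the number of nonzero coordinates of $k$. The constant may decrease at each of the at most $d$ steps.

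Suppose first that only $k_1$ and $k_2$ can be nonzero, with $|k_1|\le|k_2|$. By (\ref{block}), $S(k)$ consists of a $2\times2$ block together with the diagonal entries $S_{jj}(k)$, $j\ge3$. These entries are at least $c$, by (\ref{S11}) applied in direction $j$. The block annihilates $(q_1,q_2)$, so it is a multiple of the projection onto $(q_2,-q_1)$. The multiple is at least $S_{11}(k)$, which is at least $c$ by (\ref{S11}). Hence $S(k)\ge cP(k)$.

Suppose now that $k$ has at least three nonzero coordinates, and let $|k_l|$ be the largest. For $i\ne l$ put $v_i=q_le_i-q_ie_l$. Choose $j\notin\{i,l\}$ with $k_j\ne0$, and let $k'$ be $k$ with its $j$th coordinate set to zero. Given $w\in\R^d$, put $w'=w-(w_j/q_j)q$, so that $w'_j=0$. Using $S(k)q=0$, then Lemma \ref{mono}, and then the induction hypothesis,
$$w\cdot S(k)w=w'\cdot S(k)w'\ge w'\cdot S(k')w'\ge c\,|P(k')w'|^2.$$
The vector $v_i$ is orthogonal to both $q(k')$ and $q(k)$. So the right side is at least
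$$c\,\frac{(w'\cdot v_i)^2}{|v_i|^2}=c\,\frac{(w\cdot v_i)^2}{|v_i|^2}\ge c\,\frac{(w\cdot v_i)^2}{2q_l^2}.$$
Finally,
$$\sum_{i\ne l}\frac{(w\cdot v_i)^2}{q_l^2}=\Big|w-\frac{w_l}{q_l}q\Big|^2\ge|P(k)w|^2.$$
Averaging over $i\ne l$ completes the induction, and the proof of Theorem \ref{main}.

\subsection{The monomer correlation}

In view of Lemmas \ref{IR} and \ref{LRO}, only the lower bound in Theorem \ref{monomer} remains. By Lemma \ref{unc}, for small nonzero $p$,
$$L^{-1}\sum_{k_1}(1+\cos k_1)\,\hat G(k_1,p)\ge c/|p|.$$
By (\ref{Gup}), the terms with $|k_1|<a'|p|$ contribute at most $C(a'|p|+1/L)/|p|^2$. Those with $|k_1|>A'|p|$ contribute at most $C/(A'|p|)$. Take $a'<1$ small and $A'$ large, and suppose that $L|p|$ is large. Then some $k_1$ with $a'|p|\le|k_1|\le A'|p|$ has $\hat G(k_1,p)\ge c/|p|^2$. By Lemma \ref{mono}, the same bound holds for all $|k_1|\le a'|p|$.

Given $k$ with $C/L\le|k|\le c$, choose $p$ with all of its coordinates between $|k|/a'$ and $2|k|/a'$. Lemma \ref{mono}, applied in each of the last $d-1$ coordinates, gives $\hat G(k)\ge\hat G(k_1,p)\ge c/|k|^2$. This proves Theorem \ref{monomer}.

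\section{Infinite volume}

In this section $L\to\infty$ along the sequence which defines $\mu$. We use that $L^{-d}\sum_k\Tr S(k)=\sum_j\E J_j(0)^2\le d$.

\subsection{Scaling limits}

We prove Theorem \ref{scaling}. Let
$$F_j(k)=\eps^{d/2}\sum_xf_j\big(\eps(x+e_j/2)\big)e^{-ik\cdot(x+e_j/2)}.$$
For fixed $\eps$,
$$\Var J_\eps(f)=\lim_{L\to\infty}L^{-d}\sum_k\overline{F(k)}\cdot S(k)F(k).$$
By Poisson summation, $F(k)=\eps^{-d/2}\hat f(k/\eps)$ on $[-\pi,\pi]^d$, up to an error smaller than any power of $\eps$. So the terms with $|k|>c$ are negligible as $\eps\to0$. The boundedly many terms with $|k|<C/L$ vanish as $L\to\infty$, by (\ref{Sup}). By Theorem \ref{main}, the remaining terms lie between two constant multiples of
$$(2\pi)^{-d}\int_{|k|\le c}|P(k)F(k)|^2\,dk,$$
which tends to $\|\mathcal Pf\|_{L^2}^2$ as $\eps\to0$.

For the exponential moment, fix $j$ and some $i\ne j$. Let $\varphi(x)=\eps^{d/2}f_j(\eps(x+e_j/2))$, and define $\partial\varphi(x)=\frac12(\varphi(x)-\varphi(x-e_i))$. Put $\theta=\frac12\sum_{l=0}^{d-1}\partial^l\varphi$. Then
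$$\varphi(x)=\theta(x)+\theta(x-e_i)+\partial^d\varphi(x),$$
and therefore
$$\sum_x\varphi(x)J_j(x)=\sum_x\theta(x)\big(J_j(x)+J_j(x+e_i)\big)+O(\eps^{d/2}).$$
The error bound holds for every covering. Since $\sum_x\theta(x)^2\to\frac14\|f_j\|_{L^2}^2$, Lemma \ref{dom}, applied to all $j$ at once, gives the result.

\subsection{Dimer correlations}

We prove Theorem \ref{corr}. For even $r$, on the torus,
$$\Cov\big(n_1(0),n_1(re_1)\big)=\E J_1(0)J_1(re_1)=V^{-1}\sum_pg_p(r).$$
By (\ref{nup}) every term is nonnegative. Keep the terms with $c_0/2r\le|p|\le c_0/r$. For large $L$ there are at least $cVr^{1-d}$ of them. By Lemma \ref{disp}, each is at least $c|p|(1-A|p|)^r\ge c/r$. This gives the bound $cr^{-d}$.

Suppose that the correlations were absolutely summable under $\mu$. Then
$$s(k)=\sum_xe^{-ik\cdot x}\,\E J_1(0)J_1(x)$$
would be continuous. Comparing Fourier coefficients, $(2\pi)^{-d}s(k)\,dk$ is the weak limit of the measures $L^{-d}\sum_kS_{11}(k)\delta_k$. By Theorem \ref{main} we would have $cP_{11}\le s\le CP_{11}$ in a punctured neighborhood of $0$. But $P_{11}=0$ on the first axis, and $P_{11}=1$ on the hyperplane $k_1=0$. So $s$ cannot be continuous at $0$.

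\section{Flux through a window}

We prove Theorem \ref{window}. Let $\Phi(s)=\sin^2(Rs/2)/\sin^2(s/2)$, and write $p=(p_2,\dots,p_d)$. On the torus,
$$\Var W_R=V^{-1}\sum_pg_p(0)\prod_{j=2}^d\Phi(p_j).$$
We fix $R$ and let $L\to\infty$. By (\ref{Sup}), the term $p=0$ vanishes in the limit.

If all $|p_j|>\pi/2$ then the product is bounded. Such terms contribute at most $C$, because $V^{-1}\sum_pg_p(0)=\E J_1(0)^2\le1$. For all other $p\ne0$, (\ref{Sup}) and (\ref{gup}) give $g_p(0)\le C\sum_j|p_j|$. Since
$$\int_{-\pi}^\pi\Phi(s)\,ds=2\pi R,\qquad\int_{-\pi}^\pi|s|\,\Phi(s)\,ds\le C\log R,$$
the upper bound follows.

For the lower bound, keep only the $p$ with $|p_2|\le1/d$ and $|p_j|\le1/(dR)$ for $j\ge3$. There $g_p(0)\ge c|p_2|$ by Lemma \ref{unc}, and $\Phi(p_j)\ge cR^2$ for $j\ge3$. Hence
$$\Var W_R\ge cR^{d-2}\int_0^{1/d}\frac{\sin^2(Rs/2)}{s}\,ds\ge cR^{d-2}\log R.$$

\begin{thebibliography}{99}
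\bibitem{CSW} N. Chandgotia, S. Sheffield, C. Wolfram, Large deviations for the 3D dimer model, arXiv:2304.08468.
\bibitem{FSS} J. Fr\"ohlich, B. Simon, T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, {\it Comm. Math. Phys.} 50 (1976).
\bibitem{HL} O. Heilmann, E. Lieb, Lattice models for liquid crystals, {\it J. Stat. Phys.} 20 (1979).
\bibitem{Henley} C. Henley, The ``Coulomb phase'' in frustrated systems, {\it Annu. Rev. Condens. Matter Phys.} 1 (2010).
\bibitem{Huang} J. Huang, Height fluctuation for lozenge tilings of polygons, arXiv:2609.04789.
\bibitem{HKMS} D. Huse, W. Krauth, R. Moessner, S. Sondhi, Coulomb and liquid dimer models in three dimensions, {\it Phys. Rev. Lett.} 91 (2003).
\bibitem{KLS} T. Kennedy, E. Lieb, B. S. Shastry, The XY model has long-range order for all spins and all dimensions greater than one, {\it Phys. Rev. Lett.} 61 (1988).
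\bibitem{K.GFF} R. Kenyon, Dominos and the Gaussian free field, {\it Ann. Probab.} 29 (2001).
\bibitem{K.honey} R. Kenyon, Height fluctuations in the honeycomb dimer model, {\it Comm. Math. Phys.} 281 (2008).
\bibitem{KT} T. Koma, H. Tasaki, Symmetry breaking and finite-size effects in quantum many-body systems, {\it J. Stat. Phys.} 76 (1994).
\bibitem{LL} B. Laslier, E. Lubetzky, GFF for 3D Ising interfaces in three moves of Tetris, arXiv:2611.16943.
\bibitem{Lieb} E. Lieb, Solution of the dimer problem by the transfer matrix method, {\it J. Math. Phys.} 8 (1967).
\bibitem{Momoi} T. Momoi, An upper bound for the spin-wave spectrum of the Heisenberg antiferromagnet, {\it J. Phys. Soc. Japan} 63 (1994).
\bibitem{Montroll} E. Montroll, Random walks in multidimensional spaces, especially on periodic lattices, {\it J. SIAM} 4 (1956).
\bibitem{PS} L. Pitaevskii, S. Stringari, Uncertainty principle, quantum fluctuations, and broken symmetries, {\it J. Low Temp. Phys.} 85 (1991).
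\bibitem{QT} A. Quitmann, L. Taggi, Macroscopic loops in the 3d double-dimer model, {\it Electron. Commun. Probab.} 28 (2023).
\bibitem{SS} M. Salmhofer, E. Seiler, Proof of chiral symmetry breaking in strongly coupled lattice gauge theory, {\it Comm. Math. Phys.} 139 (1991).
\bibitem{Taggi} L. Taggi, Uniformly positive correlations in the dimer model and macroscopic interacting self-avoiding walk in $\Z^d$, $d\ge3$, {\it Comm. Pure Appl. Math.} 75 (2022).
\bibitem{Watson} G. N. Watson, Three triple integrals, {\it Quart. J. Math.} 10 (1939).
\end{thebibliography}

\end{document}
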